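\documentclass{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\renewcommand{\Re}{\mathop{\rm Re}\nolimits}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\ph}{\varphi}
\newcommand{\ee}{{\mathbf e}}
\newcommand{\UU}{{\cal U}}
\newcommand{\DD}{{\cal D}}
\newcommand{\TT}{{\cal T}}
\newcommand{\JJ}{{\cal J}}
\newcommand{\LL}{{\cal L}}
\newcommand{\GG}{{\cal G}}
\newcommand{\lag}{\langle}
\newcommand{\rag}{\rangle}
\newcommand{\dd}{{\textup d}}
\DeclareMathOperator{\Ran}{Ran}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{condition}[theorem]{Condition}
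\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Global exact controllability in finite time of the multidimensional Schr\"odinger equation with two controls}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\small\textbf{Abstract.} We consider the Schr\"odinger equation in a rectangle of arbitrary dimension $d$, driven by two scalar controls that multiply two explicit real-analytic potentials. For almost every rectangle, we prove that any two sufficiently regular states can be joined exactly in finite time. Near the ground state, the time is arbitrarily short. With $d+1$ controls, the same holds in every rectangle. The linearized system misses infinitely many directions, and we reach them through a sparse set of high energy levels that is closed under resonances. We also show that no such result holds in a ball.}\\

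{\small\textbf{R\'esum\'e.} On consid\`ere l'\'equation de Schr\"odinger dans un pav\'e de dimension $d$ quelconque, avec deux contr\^oles scalaires et des potentiels analytiques explicites. Pour presque tout pav\'e, deux \'etats assez r\'eguliers peuvent \^etre reli\'es exactement en temps fini, et en temps arbitrairement petit pr\`es de l'\'etat fondamental. Avec $d+1$ contr\^oles, cela vaut dans tout pav\'e. Un tel r\'esultat est impossible dans une boule.}\\

Keywords: Schr\"odinger equation, bilinear control, exact controllability, return method, resonances

\tableofcontents

\section{Introduction}

The subject of this paper is the control system
\begin{align}
i\dot z&=-\Delta z+u(t)Q(x)z+v(t)W(x)z,\label{E:1}\\
z|_{\partial D}&=0,\label{E:2}\\
z(0,x)&=z_0(x),\label{E:3}
\end{align}
where $D=(0,L_1)\times\dots\times(0,L_d)$ and $u,v$ are real controls. The model example of the potentials is
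\begin{equation}\label{E:ex}
Q(x)=|x|^2,\qquad W(x)=\prod_{p=1}^d\Big(1+\cos\frac{\pi x_p}{L_p}\Big).
\end{equation}
We prove that, for every $d$ and almost all side lengths, the system is globally exactly controllable in finite time between normalized states in the domain of a fixed power of the Dirichlet Laplacian. Near the ground state, it is exactly controllable in any positive time. The states attainable from the ground state with $C_0^\infty$ controls are precisely the normalized ones that belong to the domains of all powers of the Laplacian. If each term $x_p^2$ of $Q$ has its own control, these results hold in every rectangle.

We first review what is known. By a theorem of Ball, Marsden and Slemrod \cite{BMS}, exact controllability fails in any space on which the control operators are bounded. For $d=1$, Beauchard \cite{B} obtained local exact controllability in smoother spaces, using Coron's return method \cite{C} and the Nash--Moser theorem. Beauchard and Laurent \cite{BL} then gave a proof by the inverse mapping theorem. Global results on an interval are due to Beauchard and Coron \cite{BC}, Nersesyan \cite{N10}, and Morancey and Nersesyan \cite{MN}. The recent exact controllability theorems of Boussa\"id and Duca \cite{BD}, Nersesyan \cite{N26}, and Buffe, Duca and Robert \cite{BDR} are also one-dimensional. Approximate controllability is understood in any dimension; see \cite{CMSB,BCCS,N10,BP}.

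For $d\ge2$, the spectral gap on which the exact results rest is in general lost, and the linearized system can fail to be controllable in any finite time \cite{BCKL}. Nersesyan and Nersisyan \cite{NN1,NN2} avoided this difficulty by working on the time half-line. In their results on rectangles, which are the starting point of this paper, the target is an $\om$-limit point of the trajectory. In finite time, Moyano \cite{Mo} treated radial states in a disc, while Puel \cite{P} and Beauchard and Laurent \cite{BL2} used controls that depend on the space variable. Exact controllability in several dimensions is recorded as an open problem in \cite{DN}. To our knowledge, the theorems below are the first to establish it in finite time with finitely many smooth potentials and without a symmetry assumption on the states.

The linearization of \eqref{E:1}--\eqref{E:ex} at the ground state reaches only the modes that are excited in a single variable, and finitely many others. To move in the remaining directions, we follow the principle of the return method. The control $u$ produces small loops of product states that populate some very high auxiliary levels. On these levels, the transitions induced by $W$ have well separated frequencies, so $v$ can act on them one by one. Further loops bring the result down to the required levels, one variable at a time, in the manner of the Raman transitions of atomic physics.

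The price is that a correction of the modes below $N$ excites modes as high as a large power of $N$. A quadratically convergent scheme cannot absorb a loss of this kind. We choose the auxiliary levels so that the resonances of any fixed order stay in a set of about $N$ levels per variable, which can itself be controlled. This gives corrections of arbitrarily high order at a fixed polynomial cost. We apply them on shrinking time intervals, as Alabau-Boussouira, Cannarsa and Urbani \cite{ACU} do for parabolic equations (see \cite{Ma} for a survey of such iterations).

In the last part of the paper, we show that the geometry matters: in a ball, no finite family of smooth potentials gives exact controllability between smooth states.

\vspace{12pt}\textbf{Notation}\\[4pt]
We write $\lag\cdot,\cdot\rag$ and $\|\cdot\|$ for the scalar product and the norm of $L^2$, and $S$ for its unit sphere. Let $A=-\Delta$ with the Dirichlet condition. We set $H^s_{(0)}=D(A^{s/2})$, $\|z\|_s=\|A^{s/2}z\|$, and $H^\infty_{(0)}=\bigcap_sH^s_{(0)}$. The letters $p,q$ number the variables, $\N=\{1,2,\dots\}$, and $a_p=\pi^2/L_p^2$. In the variable $x_p$, we put $\ph_j=\sqrt{2/L_p}\,\sin(j\pi x_p/L_p)$. The eigenfunctions and eigenvalues of $A$ are
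$$
e_m=\ph_{m_1}\otimes\dots\otimes\ph_{m_d},\qquad \la_m=\sum_p a_pm_p^2,\qquad m\in\N^d.
$$
The ground state is $\ee=e_{(1,\dots,1)}$, and its eigenvalue is $\la$. The orthogonal projection onto the span of the $e_m$ with $\max_p m_p<N$ is denoted by $\Pi_N$. Finally, $\hat f(\mu)=\int f(t)e^{i\mu t}\dd t$.

\section{Exact controllability in finite time}

\subsection{Main results}

We consider the equation
\begin{equation}\label{E:sys}
i\dot z=-\Delta z+\sum_{p=1}^du_p(t)Q_p(x_p)z+v(t)W(x)z
\end{equation}
with conditions \eqref{E:2}, \eqref{E:3} and a real control $w=(u_1,\dots,u_d,v)$. Two cases are treated at the same time.
\begin{enumerate}
\item[(A)] \emph{Two controls.} We require $u_1=\dots=u_d$, and $(L_1,\dots,L_d)$ belongs to the set $\LL$ of Lemma \ref{L:res}. This set has full Lebesgue measure and does not depend on the potentials.
\item[(B)] \emph{$d+1$ controls.} The functions $u_p$ are independent, and $D$ is any rectangle.
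\end{enumerate}
We write $p\sim q$ if $u_p$ and $u_q$ are the same control. This always holds in case (A), and it means $p=q$ in case (B).

\begin{condition}\label{C:1}
\begin{enumerate}
\item[(i)] The functions $Q_p$ are real and bounded, $\sum_p\lag Q_p\ph_1,\ph_1\rag\ne0$, and there are $c,\sigma>0$ such that $|\lag Q_p\ph_j,\ph_m\rag|\ge c(jm)^{-\sigma}$ for all $p$ and all $j\neq m$.
\item[(ii)] The function $W$ is a real linear combination of the products $\prod_p\cos(h_p\pi x_p/L_p)$ with integers $0\le h_p\le\bar h$. For each non-empty $I\subset\{1,\dots,d\}$, the expansion of $\int W\prod_{q\notin I}\ph_1^2(x_q)\dd x_q$ contains, with a coefficient $W_I\ne0$, some term $\prod_{p\in I}\cos(h_p\pi x_p/L_p)$ in which all $h_p\ge1$.
\end{enumerate}
\end{condition}

The lower bound in (i) is of the type used in \cite{NN1}. The potentials \eqref{E:ex} satisfy Condition \ref{C:1} with $\sigma=3$, since
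$$
\lag x_p^2\ph_j,\ph_m\rag=(-1)^{j+m}\frac{8L_p^2\,jm}{\pi^2(j^2-m^2)^2},\qquad j\ne m.
$$
Property (ii) holds for a generic cosine polynomial of any degree $\bar h\ge1$. Throughout Sections 2 and 3, we assume Condition \ref{C:1} and one of (A), (B).

\begin{theorem}\label{T:loc}
For any integer $\nu\ge0$, there is an even integer $s=s(d,\sigma,\nu)$ with the following property. For any $T,\e>0$, there is $\delta>0$ such that, if $z_0,z_1\in S\cap H^s_{(0)}$ and
$$
\|z_0-\ee\|_s+\|z_1-e^{-i\la T}\ee\|_s<\delta,
$$
then some control $w\in C_0^\nu((0,T))$ with $\|w\|_{C^\nu}\le\e$ steers \eqref{E:sys} from $z(0)=z_0$ to $z(T)=z_1$. If in addition $z_0,z_1\in H^\infty_{(0)}$, then $w$ can be chosen in $C_0^\infty((0,T))$.
\end{theorem}

\begin{theorem}\label{T:glob}
Let $\nu$ and $s$ be as in Theorem \ref{T:loc}. For any $z_0,z_1\in S\cap H^s_{(0)}$ and $\e>0$, there are $T>0$ and $w\in C_0^\nu((0,T))$ with $\|w\|_{C^\nu}\le\e$ steering \eqref{E:sys} from $z(0)=z_0$ to $z(T)=z_1$. If $z_0,z_1\in H^\infty_{(0)}$, then $w$ can be chosen in $C_0^\infty((0,T))$.
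\end{theorem}

Together with Lemma \ref{L:Hs} below, this identifies an attainable set.

\begin{corollary}
The set of states attainable in finite time from any $z_0\in S\cap H^\infty_{(0)}$ with controls in $C_0^\infty((0,T))$, $T>0$, is equal to $S\cap H^\infty_{(0)}$.
\end{corollary}

\begin{remark}
Solutions are understood in $C([0,T],L^2)$, and they may leave $H^s_{(0)}$ while the control acts. We do not try to optimize $s$. The entropy obstruction of \cite[Section 4]{NN1}, proved there for smooth domains and $0<s<d$, indicates that $s$ has to grow with $d$. Our proof does not cover a single control or a general static potential.
\end{remark}

\subsection{The resolving operator}

For $w\in L^1(\R)$ with compact support, let
$$
B_w(t)=e^{itA}\Big(\sum_pu_p(t)Q_p+v(t)W\Big)e^{-itA},
$$
and define
\begin{equation}\label{E:dyson}
\UU(w)=\sum_{k=0}^\infty\DD_k(w),\qquad \DD_k(w)=(-i)^k\int_{t_1>\dots>t_k}B_w(t_1)\cdots B_w(t_k)\,\dd t.
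\end{equation}
The integrals are taken in the strong sense, and $\|\DD_k(w)\|\le(C\|w\|_{L^1})^k/k!$. If $w$ is supported in $[0,T]$, then $z(T)=e^{-iTA}\UU(w)z_0$. The operator $\UU(w)$ is unitary and depends continuously on $w\in L^1$. Controls with consecutive supports give the product of the corresponding operators. If $v=0$, then $\UU(w)$ is a tensor product of $d$ one-dimensional operators of the same form.

\begin{lemma}\label{L:Hs}
Let $w\in C_0^\infty$ and $\|w^{(n)}\|_{L^1}\le C_nF^n$ for all $n\ge0$, where $F\ge1$. Then $\|\UU(w)\psi\|_s\le CF^{s/2}\|\psi\|_s$ for every even $s$, where $C$ depends on $w$ and $F$ only through the numbers $C_n$.
\end{lemma}

\begin{proof}
A shift of the variables in \eqref{E:dyson} gives
$$
e^{i\theta A}\UU(w)\psi=\UU(w(\cdot-\theta))e^{i\theta A}\psi .
$$
Let $f=\sum_{j\le n}F^{-j}|w^{(j)}|$. The $n$-th derivative of $\DD_k(w(\cdot-\theta))$ in $\theta$ has norm at most $k^nF^n(C\|f\|_{L^1})^k/k!$. Hence $\UU(w(\cdot-\theta))$ is smooth in $\theta$, and its $n$-th derivative is $O(F^n)$. It remains to differentiate the identity $s/2$ times at $\theta=0$.
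\end{proof}

\subsection{Proof of Theorem \ref{T:loc}}\label{S:iter}

We use the following proposition, which is established in Section \ref{S:key}. Its essential feature is that neither $K$ nor the exponent in \eqref{E:k1} depends on the precision $\ell$.

\begin{proposition}\label{P:key}
For any $\rho\ge2$, there is $K=K(d,\sigma,\rho)$ such that the following holds for every integer $\ell\ge2$ and all sufficiently large integers $N$. If $t_0\in\R$, $\psi\in S$, and $\|\psi-\ee\|\le N^{-K}$, then there is $w\in C_0^\infty((t_0,t_0+C(\ln N)^{-1/3}))$ such that
\begin{gather}
\|w^{(n)}\|_{L^1}\le C_nN^{100dn-\rho},\qquad n\ge0,\label{E:k1}\\
\|\UU(w)\psi-\ee\|\le C\big(N^{-\ell}+\|(1-\Pi_N)\psi\|\big).\label{E:k2}
\end{gather}
The constants $C,C_n$ and the threshold for $N$ may depend on $\rho$ and $\ell$, but not on $N$, $t_0$, or $\psi$.
\end{proposition}

\textbf{Step 1.} Let $b=300d$ and $\rho_\nu=100d(\nu+1)+2$. Take an increasing sequence of integers $K_\nu\ge K(d,\sigma,\rho_\nu)$, and put
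$$
s_\nu=2bK_\nu+2,\qquad \ell_\nu=bK_{\nu+1}+1.
$$
We prove the theorem with $s=s_\nu$. A pair $(\psi,N)$ with $\psi\in S$ is called \emph{$\nu$-good} if
$$
\|\psi-\ee\|\le N^{-K_\nu},\qquad\|\psi\|_{s_\nu}\le N^{s_\nu/2}.
$$
Apply Proposition \ref{P:key} with $\rho_\nu,\ell_\nu$ to such a pair, and set $\psi'=\UU(w)\psi$. By Lemma \ref{L:Hs}, for every even $s'$ we have
\begin{equation}\label{E:it}
\|\psi'\|_{s'}\le CN^{50ds'}\|\psi\|_{s'},\qquad
\|\psi'-\ee\|\le C\big(N^{-\ell_\nu}+N^{-s'}\|\psi\|_{s'}\big),
\end{equation}
where $C=C(s',\nu)$. Taking $s'=s_\nu$, we see that $(\psi',N^b)$ is $\nu$-good once $N$ exceeds some number $\bar N_\nu$. By \eqref{E:k1}, we may also assume that $\|w\|_{C^\nu}\le1/N$ for such $N$.

\vspace{6pt}\textbf{Step 2.} Fix a large $N_0$. If $\psi_0\in S$ is close enough to $\ee$ in $H^{s_\nu}_{(0)}$, then $(\psi_0,N_0)$ is $\nu$-good. Repeating Step 1 on consecutive intervals, we obtain $\nu$-good pairs $(\psi_n,N_n)$ with $N_{n+1}=N_n^b$, so that $\psi_n\to\ee$ in $L^2$. The total time is at most $C_\nu(\ln N_0)^{-1/3}$, which is less than $T/8$ for large $N_0$. The $n$-th control has $C^\nu$ norm at most $1/N_n$. Hence the sum $w$ of these controls belongs to $C_0^\nu((0,T/2))$, and
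\begin{equation}\label{E:null}
\UU(w)\psi_0=\ee,\qquad\|w\|_{C^\nu}\le1/N_0\le\e.
\end{equation}

\vspace{6pt}\textbf{Step 3.} Suppose that $\psi_0\in H^\infty_{(0)}$. The first inequality in \eqref{E:it} gives
$$
\|\psi_n\|_{s'}\le C^nN_n^{50ds'/(b-1)}\|\psi_0\|_{s'}\le N_n^{s'/2}
$$
for any fixed even $s'>0$ and all large $n$. The second inequality, with $s'=s_{\nu+1}$, then shows that $(\psi_n,N_n)$ is $(\nu+1)$-good for all large $n$. Choose such an $n\ge1$ with $N_n\ge\bar N_{\nu+1}$ and $C_{\nu+1}(\ln N_n)^{-1/3}\le2^{-\nu-3}T$, and continue from there with $\nu+1$ in place of $\nu$. We repeat this change indefinitely. The total time is at most $3T/8$, and the successive controls tend to zero with all their derivatives. Thus \eqref{E:null} holds with $w\in C_0^\infty((0,T/2))$.

\vspace{6pt}\textbf{Step 4.} By \eqref{E:null}, we can steer $z_0$ to $e^{-i\la T/2}\ee$ in time $T/2$. There is also a controlled trajectory $y$ with $y(0)=e^{-i\la T}\bar z_1$ and $y(T/2)=e^{-i\la T/2}\ee$. The function $e^{-i\la T}\overline{y(T-t)}$ solves \eqref{E:sys} on $[T/2,T]$ with the reversed control, and it goes from $e^{-i\la T/2}\ee$ to $z_1$. \qed

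\subsection{Proof of Theorem \ref{T:glob}}

\begin{proposition}\label{P:app}
For any even $s$, any $z_0\in S\cap H^s_{(0)}$, $\nu\ge0$, and $\e>0$, there is $w\in C_0^\infty((0,\infty))$ such that $\|w\|_{C^\nu}\le\e$ and $\|\UU(w)z_0-\ee\|_s<\e$.
\end{proposition}

The iteration of Section \ref{S:iter} can begin at any time. Combined with this proposition, it gives a small control with $\UU(w)z_0=\ee$. Then $z(T_0)=\ee$ for any large $T_0\in(2\pi/\la)\N$. Doing the same for $\bar z_1$ and reversing time, we obtain Theorem \ref{T:glob}. The assertion about smooth states follows from Lemma \ref{L:Hs} and Step 3 above.

The proof of Proposition \ref{P:app} combines averaging, as in \cite{Ch,BCCS}, with an algebraic argument known in quantum computation \cite{BBN}. We include it because we need high norms and the spectrum may be degenerate.

\begin{proof}[Proof of Proposition \ref{P:app}]
\textbf{Step 1.} Let $\GG$ be the set of unitary operators $G$ that are bounded on $H^s_{(0)}$ and have the following property: for any $\psi\in H^s_{(0)}$ and $t_0\in\R$, the vector $G\psi$ is an $H^s_{(0)}$-limit of vectors $\UU(w)\psi$ with $w\in C_0^\infty((t_0,\infty))$ and $\|w\|_{C^\nu}\le\e$. This set is stable under products: approximate $G_1$ at $\psi$, and then $G_2$ at the vector just obtained. It is also closed in the operator norm of $H^s_{(0)}$.

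Let $\mathfrak g$ be the set of skew-adjoint operators $Z$, bounded on $L^2$ and $H^s_{(0)}$, such that $e^{tZ}\in\GG$ for all $t\in\R$. By the product and commutator formulas for bounded operators, $\mathfrak g$ is a real Lie algebra.

\vspace{6pt}\textbf{Step 2.} Let $B$ be $W$ or $\sum_{q\sim p}Q_q$, and let $\om>0$. Define $B_\om$ by keeping the entries $\lag Be_m,e_j\rag$ with $\la_j-\la_m=\om$ and replacing the others by zero. This operator is bounded on $L^2$ and on $H^s_{(0)}$. We claim that
\begin{equation}\label{E:av}
Z=-i(cB_\om+\bar cB_\om^*)\in\mathfrak g\qquad\text{for all }c\in\C.
\end{equation}
Take a real $\chi\in C_0^\infty((0,1))$ with integral $1$, and drive $B$ by
$$
w_L(t)=2L^{-1}\chi((t-t_0)/L)\Re(ce^{-i\om t}).
$$
In the variable $\theta=(t-t_0)/L$, the generators $Z_L(\theta)=-iLB_{w_L}(t)$ are uniformly bounded. Moreover, $\int_0^\theta Z_L\to(\int_0^\theta\chi)Z$ strongly and uniformly in $\theta$ as $L\to\infty$. On each $e_m$, this follows from the Riemann--Lebesgue lemma and dominated convergence.

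Approximating by step functions, we deduce that $\int_0^\theta Z_Ly_L\to\int_0^\theta\chi Zy$ uniformly whenever $y_L\to y$ in $C([0,1],L^2)$. By induction, each term of \eqref{E:dyson} converges, so $\UU(w_L)\to e^Z$ strongly in $L^2$. Lemma \ref{L:Hs} bounds $\UU(w_L)$ uniformly on $H^s_{(0)}$ and $H^{s+2}_{(0)}$. By interpolation and density, the convergence is strong in $H^s_{(0)}$. Since $\|w_L\|_{C^\nu}\to0$, this proves \eqref{E:av}.

\vspace{6pt}\textbf{Step 3.} Let us show that $\mathfrak g$ contains, for all $p$ and $n$, the algebra $\mathfrak{su}(n)$ acting on $\ph_1,\dots,\ph_n$ in the variable $x_p$. Assume this for some $n\ge1$, and apply \eqref{E:av} with $B=\sum_{q\sim p}Q_q$ and $\om=a_p(2n+1)$. Only $Q_p$ contributes to $B_\om$, because $a_p/a_q$ is irrational for $q\sim p$, $q\ne p$ (Lemma \ref{L:res}). The solutions of $j^2-m^2=2n+1$ are $(j,m)=(n+1,n)$ and possibly some pairs with $j\le n$. The latter can be subtracted by the induction hypothesis. The remaining entry is non-zero by Condition \ref{C:1}, and we generate $\mathfrak{su}(n+1)$.

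\vspace{6pt}\textbf{Step 4.} Let $h$ be given by Condition \ref{C:1}(ii) for $I=\{1,\dots,d\}$. Fix $m$ with all $m_p>\bar h$, so that $\lag We_m,e_{m+h}\rag\ne0$, and put $\om=\la_{m+h}-\la_m$. Let $X_p$ act in the variable $x_p$, multiplying $\ph_{m_p}$ by $i$, $\ph_{m_p+h_p}$ by $-i$, and the other $\ph_j$ by $0$. The operator
$$
[X_1,[X_2,\dots,[X_d,W_\om-W_\om^*]\dots]]\in\mathfrak g
$$
is non-zero, has finitely many non-zero entries, and is off-diagonal in each variable. For large $n$, it therefore lies in $i\,\mathfrak h_n^{\otimes d}$, where $\mathfrak h_n$ is the real space of traceless Hermitian $n\times n$ matrices. The action of $\mathfrak{su}(n)^{\oplus d}$ on this space is irreducible, since its complexification is an outer tensor product of adjoint representations of $\mathfrak{sl}_n(\C)$. Thus $i\,\mathfrak h_n^{\otimes d}\subset\mathfrak g$.

A Hermitian matrix of size $n-1$ extends to an element of $\mathfrak h_n$ by one diagonal entry. Hence every skew-adjoint operator on $\Ran\Pi_n$ is the restriction of some $Z\in i\,\mathfrak h_n^{\otimes d}$ that preserves $\Ran\Pi_n$. Choose $Z$ so that $e^Z\Pi_nz_0=\|\Pi_nz_0\|\ee$. The operator $e^Z$ is the identity on $\Ran(1-\Pi_{n+1})$. It preserves $\Ran(\Pi_{n+1}-\Pi_n)$, where $\|\cdot\|_s$ is equivalent to $n^s\|\cdot\|$ uniformly in $n$. Consequently,
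$$
\big\|e^Zz_0-\|\Pi_nz_0\|\ee\big\|_s\le C\|(1-\Pi_n)z_0\|_s\to0\quad\text{as }n\to\infty.\qedhere
$$
\end{proof}

\section{Corrections of arbitrary order}\label{S:key}

This section contains the proof of Proposition \ref{P:key}. We fix $\ell\ge2$, take $N$ large, and set $\tau=(\ln N)^{-1/3}$, so that $e^{C/\tau^2}=N^{o(1)}$. Two conventions are used.
\begin{itemize}
\item The constants $C$, $C_n$, and those in $O(\cdot)$ may depend on $\ell$, $\rho$, the rectangle, and the potentials. They do not depend on $N$, on the states, or on the starting time of a control, which is arbitrary.
\item The exponents $\kappa,\kappa_0,\kappa_1$ depend only on $d$ and $\sigma$. The value of $\kappa$ may change from line to line.
\end{itemize}

\subsection{Pulses and resonances}

The next two lemmas are proved in the Appendix.

\begin{lemma}\label{L:res}
There are a set $\LL\subset(0,\infty)^d$ of full measure and, for large $N$, integers $R_p\in[N^{40d+4p},2N^{40d+4p}]$, $1\le p\le d$, such that the following holds in both cases \textup{(A)} and \textup{(B)}.
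\begin{enumerate}
\item[(i)] If $p\sim q$ and $p\neq q$, then $|a_pn-a_qn'|\ge cn^{-2}$ for some $c>0$ and all integers $n\ne0$ and $n'$.
\item[(ii)] Let $N$ be large, $j\in\N$, and
\begin{equation}\label{E:res}
a_pj^2=\sum_{q\sim p}a_q(\alpha_qR_q^2+\beta_qR_q)+\gamma,
\end{equation}
where $\alpha_q,\beta_q\in\Z$, $\gamma\in\R$, $|\alpha_q|,|\gamma|\le N^4$, and $|\beta_q|\le N^2$. Then $\alpha_q=\beta_q=0$ for $q\ne p$, and there are integers $k\ge0$ and $r$ such that
$$
j=kR_p+r,\qquad\alpha_p=k^2,\qquad\beta_p=2kr,\qquad\gamma=a_pr^2.
$$
\end{enumerate}
\end{lemma}

\begin{lemma}\label{L:mom}
Suppose that every interval of length $y$ contains at most $C_*(1+\sqrt y)$ points of a set $\Lambda\subset\R$, and let $\om\in\Lambda$. On any interval of length $\tau\le1$, there is a function $g\in C_0^\infty$ such that
$$
\hat g(0)=1,\qquad\hat g(\mu-\om)=0\ \text{ for }\mu\in\Lambda\setminus\{\om\},\qquad
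\|g^{(n)}\|_{L^1}\le C_n\varpi\,\tau^{-n}e^{C/\tau^2}.
$$
Here $\varpi$ is the product of $|\mu-\om|^{-1}$ over $\mu\in\Lambda$ with $0<|\mu-\om|<1$, and $C,C_n$ depend on $\Lambda$ only through $C_*$.
\end{lemma}

We call $g$ an \emph{envelope for $(\Lambda,\om)$}. For any $g$, $\om$, and $c\in\C$, the real function $f=2\Re(ce^{-i\om t}g)$ satisfies
\begin{equation}\label{E:hat}
\hat f(\mu)=c\,\hat g(\mu-\om)+\bar c\,\overline{\hat g(-\mu-\om)}.
\end{equation}
In particular, if $\Lambda=-\Lambda$ and $g$ is an envelope for $(\Lambda,\om)$, then $\hat f$ vanishes on $\Lambda\setminus\{\pm\om\}$. Its value at $\om$ is $c$ if $\om\neq0$, and $2\Re c$ if $\om=0$.

Let $\Omega_p(M)$ be the set of right-hand sides of \eqref{E:res} with $|\alpha_q|,|\gamma|\le M^2$ and $|\beta_q|\le M$. Define
$$
\Gamma_p(M)=\{kR_p+r\in\N:\ k,r\in\Z,\ k\ge0,\ (k+1)(|r|+1)\le M\},
$$
and let $P_M$ be the orthogonal projection onto the span of the $e_m$ with $m\in\prod_p\Gamma_p(M)$. The set $\Gamma_p(M)$ has $O(M\ln M)$ elements, and $\Ran\Pi_N\subset\Ran P_N$. We have $\Omega_p(M)\pm\Omega_p(M')\subset\Omega_p(M+M')$, and the elements of $\Omega_p(N^2)$ are bounded by $N^{100d}$. For $M\le N^2$,
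\begin{equation}\label{E:clos}
j\in\Gamma_p(M)\ \Rightarrow\ a_pj^2\in\Omega_p(CM),\qquad
a_pj^2\in\Omega_p(M)\ \Rightarrow\ j\in\Gamma_p(CM).
\end{equation}
The first implication is immediate, and the second follows from Lemma \ref{L:res}(ii). From now on, $N\le M\le CN^{3/2}$, and all estimates are uniform in $M$.

\begin{definition}
A \emph{pulse} of order $M$ and amplitude $\eta$ is a control whose components are finite sums $\sum_\om e^{-i\om t}g_\om(t)$, where the $g_\om$ belong to $C_0^\infty$ of a common interval of length $\tau$ and
$$
\sum_\om\|g_\om^{(n)}\|_{L^1}\le C_n\eta\,\tau^{-n},\qquad n\ge0.
$$
It must be of one of two types. In a \emph{separable} pulse, $v=0$ and the frequencies $\om$ of $u_p$ lie in $\Omega_p(M)$. In a \emph{coupling} pulse, all $u_p$ vanish and the frequencies of $v$ are bounded by $N^{100d}$. A \emph{train} of order $M$ and amplitude $\eta$ is a sequence of at most $C$ such pulses on consecutive intervals.
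\end{definition}

For a train $w$ of amplitude $\eta\le1$, we have
\begin{gather}
\|\UU(w)-1\|\le C\eta,\qquad\|\UU(w)-1-\DD_1(w)\|\le C\eta^2,\label{E:small}\\
\|w^{(n)}\|_{L^1}\le C_n\eta N^{100dn}.\label{E:der}
\end{gather}

\begin{lemma}\label{L:conf}
If $w$ is a train of order $M$ and amplitude $1/N$, then
$$
\|(1-P_{CM})\UU(w)P_M\|\le CN^{-\ell}.
$$
\end{lemma}

\begin{proof}
It suffices to consider one pulse. The terms of \eqref{E:dyson} with $k>\ell$ contribute $O(N^{-\ell})$. The operator $W$ changes each index by at most $\bar h$, so it maps $\Ran P_M$ into $\Ran P_{CM}$. This settles the case of a coupling pulse.

For a separable pulse, both $\UU(w)$ and $P_M$ are tensor products, and we may work in one variable $x_p$. Let $A_p=-\partial_{x_p}^2$ and $Q_p(t)=e^{itA_p}Q_pe^{-itA_p}$. Up to the factor $(-i)^k$, the term of degree $k\le\ell$ is a sum of operators $Y(0)$, where
$$
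Y(\theta)=\int_{t_1>\dots>t_k}\prod_{l=1}^ke^{-i\om_lt_l}g_{\om_l}(t_l-\theta)\,Q_p(t_1)\cdots Q_p(t_k)\,\dd t.
$$
Let $m\in\Gamma_p(M)$ and $E=a_pm^2+\om_1+\dots+\om_k$. Shifting the variables, we get $e^{i\theta(A_p-E)}Y(0)\ph_m=Y(\theta)\ph_m$. Therefore
$$
\|(A_p-E)^nY(0)\ph_m\|\le\|Y^{(n)}(0)\|,
$$
and the sum of the right-hand sides over $\om_1,\dots,\om_k$ is at most $C_n\tau^{-n}$.

Since $E\in\Omega_p(CM)$, it follows from \eqref{E:clos} that $|a_pj^2-E|>N$ for all $j\notin\Gamma_p(C'M)$, if $C'$ is large. Summing over $m$, we see that the part of the term that leads from $\Gamma_p(M)$ to the complement of $\Gamma_p(C'M)$ has norm at most $C_nN^2(N\tau)^{-n}$. It remains to take $n$ large.
\end{proof}

\subsection{Control of product states}

Let $\TT$ be the real subspace of $L^2$ spanned by $i\ee$ and by the vectors $e_m,ie_m$ for which exactly one index $m_p$ differs from $1$. Let $P_\TT$ be the real orthogonal projection onto $\TT$. It commutes with $P_M$.

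\begin{lemma}\label{L:lin}
There is $\kappa_0$ such that, for any $\zeta\in\TT\cap\Ran P_M$, some separable pulse $w$ of order $CM$ and amplitude $N^{\kappa_0}\|\zeta\|$ satisfies $\DD_1(w)\ee=\zeta$.
\end{lemma}

\begin{proof}
Let $e_{p,j}$ be the eigenfunction with index $j$ in the variable $x_p$ and index $1$ elsewhere. Then
$$
\DD_1(w)\ee=-i\sum_{p}\sum_{j\ge1}\hat u_p(a_p(j^2-1))\lag Q_p\ph_1,\ph_j\rag e_{p,j}.
$$
Thus we have to prescribe $\hat u_p$ on $\Lambda_p=\{\pm a_q(j^2-1):j\ge1,\ q\sim p\}$. At $0$, we take the same real value for all $p$, chosen to give the component of $\zeta$ along $i\ee$. The frequencies $a_q(j^2-1)$ with $j\ge2$, $q\sim p$ are distinct by Lemma \ref{L:res}(i). By Condition \ref{C:1}(i), there are at most $N^\kappa$ non-zero prescribed values, each bounded by $N^\kappa\|\zeta\|$. They occur at frequencies $\om\in\Omega_p(CM)$.

We obtain them by summing functions \eqref{E:hat} with envelopes for $(\Lambda_p,\om)$. The counting hypothesis of Lemma \ref{L:mom} is clear. Each progression $a_q\Z$, $q\sim p$, has at most one point at distance less than $a_q/2$ from $\om$. By Lemma \ref{L:res}(i), this point either equals $\om$ or lies at distance at least $N^{-\kappa}$ from it. Hence $\varpi\le N^\kappa$, which gives the required amplitude.
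\end{proof}

A \emph{product state} is a vector $\phi_1\otimes\dots\otimes\phi_d\in S$.

\begin{lemma}\label{L:prod}
Let $\phi,\phi'$ be product states at distance at most $\epsilon\le N^{-2\kappa_0-2}$ from $\ee$. Suppose that $\|(1-P_M)\phi\|+\|(1-P_M)\phi'\|\le CN^{-\ell}$. Then there is a train $w$ of order $CM$ and amplitude $N^{\kappa_0}\epsilon$ such that $\|\UU(w)\phi-\phi'\|\le CN^{-\ell}$.
\end{lemma}

\begin{proof}
Consider the mapping
$$
(\theta,\xi_1,\dots,\xi_d)\mapsto e^{i\theta}\bigotimes_p\big(\sqrt{1-\|\xi_p\|^2}\,\ph_1+\xi_p\big),\qquad\theta\in\R,\ \xi_p\perp\ph_1.
$$
It is smooth near zero, and its differential at zero is an isometry onto $\TT$. Every product state at distance at most $3\epsilon$ from $\ee$ is the image of a point of norm $O(\epsilon)$. So any two such states satisfy
\begin{equation}\label{E:tan}
\|(1-P_\TT)(\phi'-\phi)\|\le C\epsilon\|\phi'-\phi\|.
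\end{equation}
Let $\delta=\|\phi'-\phi\|\le2\epsilon$, and apply Lemma \ref{L:lin} to $\zeta=P_MP_\TT(\phi'-\phi)$. By \eqref{E:small}, we have $\UU(w)\phi=\phi+\zeta+O(N^{2\kappa_0}\epsilon\delta)$. Together with \eqref{E:tan}, this gives
$$
\|\UU(w)\phi-\phi'\|\le\delta/N+CN^{-\ell}.
$$
If the pulse does not decrease the distance to $\phi'$, then $\delta=O(N^{-\ell})$, and we stop without applying it. Otherwise, $\UU(w)\phi$ is a product state at distance at most $3\epsilon$ from $\ee$. By Lemma \ref{L:conf}, it satisfies the hypothesis on $1-P_M$ with $CM$ in place of $M$, so the argument can be repeated. At most $\ell$ repetitions are needed.
\end{proof}

\subsection{Proof of Proposition \ref{P:key}}

For $N\le M\le N^{4/3}$, we set $H=\lceil MN^{1/(4\ell)}\rceil$. Then $H\le N^{3/2}$ and $M=o(H)$.

\begin{definition}\label{D:acc}
A real subspace $E\subset L^2$, depending on $N$ and $M$, is \emph{accessible} if for every $\rho\ge2$ there is $K=K(d,\sigma,\rho)$ with the following property. For large $N$ and any $\zeta\in E$ with $\|\zeta\|\le N^{-K}$, there is a train $w$ of order $CH$ and amplitude $N^{-\rho}$ such that
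\begin{equation}\label{E:acc}
\|\UU(w)\ee-\ee-\zeta\|\le CN^{-\rho}\|\zeta\|+CN^{-\ell}.
\end{equation}
\end{definition}

The following result is proved in the next subsection.

\begin{proposition}\label{P:acc}
The space $\{\zeta\in\Ran P_M:\Re\lag\zeta,\ee\rag=0\}$ is accessible.
\end{proposition}

Let $K\ge2$ be the corresponding exponent, and put $\delta=N^{-\ell}+\|(1-\Pi_N)\psi\|$. Starting from $\psi_0=\psi$ and $M_0=N$, we construct states $\psi_n=\ee+\xi_n\in S$ and numbers $M_n$, $n\le\ell$, such that
$$
\|\xi_n\|\le N^{-K},\qquad M_n\le CN^{1+n/(4\ell)},\qquad\|(1-P_{M_n})\psi_n\|\le C\delta.
$$
Note that $M_n\le N^{4/3}$. Apply Proposition \ref{P:acc} with $M=M_n$ to
$$
\zeta=-P_{M_n}\xi_n+\Re\lag\xi_n,\ee\rag\ee,
$$
whose norm is at most $\|\xi_n\|$, and put $\psi_{n+1}=\UU(w)\psi_n$. Since $\psi_n\in S$, we have $\Re\lag\xi_n,\ee\rag=-\|\xi_n\|^2/2$. Hence \eqref{E:small} and \eqref{E:acc} give
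$$
\|\xi_{n+1}\|\le\|(1-P_{M_n})\psi_n\|+\|\xi_n\|^2+CN^{-\rho}\|\xi_n\|+CN^{-\ell}\le\|\xi_n\|/N+C\delta.
$$
If $\|\xi_{n+1}\|\ge\|\xi_n\|$, then $\|\xi_n\|=O(\delta)$, and we stop at $\psi_n$. Otherwise we continue. Lemma \ref{L:conf} provides the required bound on $(1-P_{M_{n+1}})\psi_{n+1}$ with $M_{n+1}=CH$.

After at most $\ell$ steps, we obtain \eqref{E:k2}. The whole control is a train of amplitude $N^{-\rho}$. It lasts at most $C\tau$, and \eqref{E:k1} follows from \eqref{E:der}. \qed

\subsection{Proof of Proposition \ref{P:acc}}

\textbf{Step 1: the auxiliary levels.} Fix $p$, and let $\Gamma_p^*=\Gamma_p(M)\setminus\{1\}$. Each $m\in\Gamma_p^*$ is uniquely written as $m=k_0(m)R_p+r_0(m)$ with $k_0\ge0$ and $(k_0+1)(|r_0|+1)\le M$. We choose integers
\begin{equation}\label{E:range}
k(m)\in\big[H,(1+1/(2\bar h))H\big],\qquad m\in\Gamma_p^*,
\end{equation}
in such a way that
\begin{align}
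&k(m')^2-k(m)^2+k_0(m)^2&&\text{is not a square if }m\ne m',\label{E:sq1}\\
&k(m)^2-k_0(m)^2&&\text{is not a square if }k_0(m)\neq0.\label{E:sq2}
\end{align}
This can be done one element at a time. The new value $k=k(m)$ must not solve, with $y\in\Z$, any of the equations
$$
k^2+y^2=k(m')^2+k_0(m)^2,\qquad k^2-y^2=k(m')^2-k_0(m')^2,
$$
where $m'$ is an earlier element, nor $k^2-y^2=k_0(m)^2$ when $k_0(m)\ne0$. The right-hand sides are positive integers bounded by $N^4$. By the divisor bound, each equation has $O(N^{1/(8\ell)})$ solutions. Thus only $O(N^{1/(8\ell)}M\ln M)=o(H)$ values are excluded.

We put $J_p(m)=k(m)R_p+1$ and $\JJ_p=J_p(\Gamma_p^*)$. The mapping $J_p$ is injective by \eqref{E:sq1}. For $I'\subset I\subset\{1,\dots,d\}$ with $I\ne\varnothing$, let $E(I,I')$ be the complex span of the $e_m$ such that
$$
m_p\in\Gamma_p^*\ \ (p\in I'),\qquad m_p\in\JJ_p\ \ (p\in I\setminus I'),\qquad m_p=1\ \ (p\notin I).
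$$
The space in Proposition \ref{P:acc} is the orthogonal sum of $i\R\ee$ and the spaces $E(I,I)$. An orthogonal sum of two accessible spaces is accessible: apply the two trains in succession and use \eqref{E:small}. The line $i\R\ee$ is accessible by Lemma \ref{L:lin} and \eqref{E:small}. So it suffices to prove that each $E(I,I')$ is accessible, and we do this by induction on $I'$.

\vspace{6pt}\textbf{Step 2: the space $E(I,\varnothing)$.} Let $h_p$, $p\in I$, be given by Condition \ref{C:1}(ii), and put $h_p=0$ for $p\notin I$. Let $\eta=N^{-\rho-2\kappa_0-3}$, and consider the product state $\phi$ with factors
$$
\phi_p=\sqrt{1-\eta^2|\JJ_p|}\,\ph_1+\eta\sum_{j\in\JJ_p}\ph_{j+h_p}\quad(p\in I),\qquad\phi_p=\ph_1\quad(p\notin I).
$$
Then $\phi\in\Ran P_{CH}$ and $\|\phi-\ee\|\le N\eta$.

Call a pair $n\to n'$ a \emph{transition} if $\lag\phi,e_n\rag\ne0$ and $\lag We_n,e_{n'}\rag\neq0$. Its frequency is $\la_{n'}-\la_n$. Let $\Lambda$ consist of all these frequencies and their opposites. Each frequency has the form
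$$
\sum_{p\in I}2a_p\beta_pR_p+\gamma,
$$
where $\gamma$ belongs to a finite set independent of $N$. Here $\beta_p=0$ if $n_p=1$, and $\beta_p=(n'_p-n_p)k$ if $n_p=kR_p+1+h_p$. As $|\beta_p|\le CH$ and $R_{p+1}\ge N^4R_p/2$, different vectors $\beta$ give numbers at distance at least $cR_1$ from each other. Moreover, $|\Lambda|\le CH^d\le\sqrt{R_1}$. Thus Lemma \ref{L:mom} applies to $\Lambda$, with $\varpi\le C$.

For each basis vector $e_j$ of $E(I,\varnothing)$, let $\mu_j=\la_j-\la_{j+h}$. We claim that $j+h\to j$ is the only transition of frequency $\mu_j$, and that no transition has frequency $-\mu_j$. Indeed, let $n\to n'$ have frequency $\pm\mu_j$, and write $j_p=k_pR_p+1$ for $p\in I$. Then $\beta_p=\mp h_pk_p$. Two distinct integers in $[1,\bar h]$ differ by a factor greater than $1+1/(2\bar h)$, so \eqref{E:range} forces
$$
n_p=j_p+h_p,\qquad n_p'=n_p\mp h_p,\qquad p\in I.
$$
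For $p\notin I$, we have $n_p=1$, and the contribution $a_p(n_p'^2-1)$ to the frequency is non-negative. With the upper sign, these contributions must vanish, so $n'=j$. With the lower sign, the frequency is at least $\la_{j+2h}-\la_{j+h}>-\mu_j$, which is a contradiction. The claim is proved.

Given $\zeta=\sum_j\zeta_je_j\in E(I,\varnothing)$, take the coupling pulse $w_2$ with
$$
v=2\Re\sum_jc_je^{-i\mu_jt}g_j,\qquad c_j=i(2/\eta)^{|I|}W_I^{-1}\zeta_j,
$$
where $g_j$ is an envelope for $(\Lambda,\mu_j)$. Since $\lag We_{j+h},e_j\rag=2^{-|I|}W_I$, the claim and \eqref{E:hat} give $\DD_1(w_2)\phi=\zeta$. The amplitude of $w_2$ is $\eta_2=N^\kappa\eta^{-d}\|\zeta\|$. If $K=K(d,\sigma,\rho)$ is large and $\|\zeta\|\le N^{-K}$, then $\eta_2\le N^{-\rho}$ and $\eta_2^2\le N^{-\rho}\|\zeta\|$.

By Lemma \ref{L:prod}, there are trains $w_1$ and $w_3$, of order $CH$ and amplitude $N^{-\rho}$, that take $\ee$ to $\phi$ and $\phi$ to $\ee$ up to $O(N^{-\ell})$. Applying $w_1,w_2,w_3$ in succession to $\ee$, we arrive at
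$$
\UU(w_3)(\phi+\zeta)+O(\eta_2^2+N^{-\ell})=\ee+\zeta+O(N^{-\rho}\|\zeta\|+N^{-\ell}).
$$
Thus $E(I,\varnothing)$ is accessible.

\vspace{6pt}\textbf{Step 3: a loop that lowers one index.} Let $p\in I\setminus I'$ and $E'=E(I,I'\cup\{p\})$. Let $\mathsf J:E'\to E(I,I')$ be the isometry that replaces $\ph_m$ by $\ph_{J_p(m)}$ in the variable $x_p$. We show that there is $\kappa_1$ with the following property. For $\eta=N^{-\rho-\kappa_1}$, some train of order $CH$ and amplitude $N^{-\rho}$ has a resolving operator $G$ such that
\begin{equation}\label{E:G}
\|G\ee-\ee\|\le CN^{-\ell},\qquad\|G\mathsf J\zeta-\mathsf J\zeta-\eta\zeta\|\le CN^{\kappa_1}\eta^2\|\zeta\|\quad(\zeta\in E').
\end{equation}
For $m\in\Gamma_p^*$, let $\om_m=a_p(m^2-J_p(m)^2)$, and let $g_m$ be an envelope for $(\{a_pj^2\}_{j\ge1},a_pm^2)$. Define a separable pulse $w$ by $u_q=0$ for $q\not\sim p$ and
$$
u_q=2\eta\Re\sum_{m\in\Gamma_p^*}\frac{i\,e^{-i\om_mt}g_m(t)}{\lag Q_p\ph_{J_p(m)},\ph_m\rag}\qquad\text{for }q\sim p.
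$$
It has order $CH$ and amplitude $N^\kappa\eta$. The operator $\DD_1(w)$ is the sum over $q\sim p$ of the one-dimensional operators
$$
\ph_n\mapsto-i\sum_j\hat u_q(a_q(j^2-n^2))\lag Q_q\ph_n,\ph_j\rag\ph_j.
$$
We expand $\hat u_q$ by \eqref{E:hat}, and consider $n\in\Gamma_q(CH)$. The term with frequency $\pm\om_m$ is called \emph{resonant} at $j$ if
$$
|a_qj^2-(a_qn^2\pm\om_m)|\le N.
$$
Since $|\hat g_m(\mu)|\le|\mu|^{-l}\|g_m^{(l)}\|_{L^1}$ for all $l$, the non-resonant terms contribute less than any negative power of $N$. A resonant term gives a relation \eqref{E:res}, to which we apply Lemma \ref{L:res}(ii). We write $k,k_0,r_0$ for $k(m),k_0(m),r_0(m)$.

\vspace{4pt}\emph{Case 1: $q\neq p$.} Here $\alpha_p=\pm(k_0^2-k^2)\ne0$, so there is no resonance.

\vspace{4pt}\emph{Case 2: $q=p$ and $n=J_p(m')$.} Put $k'=k(m')$. For the frequency $+\om_m$, we have $\alpha_p=k'^2-k^2+k_0^2$. By \eqref{E:sq1}, a resonance requires $m=m'$. For $m=m'$, the sum of the terms over all $j$ is exactly $\eta\ph_{m'}$, because $\hat g_m(a_p(j^2-m^2))=\delta_{jm}$. For the frequency $-\om_m$, we have $\alpha_p=k'^2+k^2-k_0^2$ and $\beta_p=2(k'+k-k_0r_0)$. A resonance would make
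$$
\frac{\beta_p}{2\sqrt{\alpha_p}}=\frac{k+k'}{\sqrt{k^2+k'^2}}+o(1)
$$
an integer. By \eqref{E:range}, this number lies between $1.3$ and $1.5$, so there is none.

\vspace{4pt}\emph{Case 3: $q=p$ and $n=1$.} For $+\om_m$, we have $\alpha_p<0$, and there is no resonance. For $-\om_m$, we have $\alpha_p=k^2-k_0^2$. By \eqref{E:sq2}, a resonance requires $k_0=0$. Then $\beta_p=2k$, so $j=J_p(m)$. The corresponding term contains the factor $\overline{\hat g_m(a_p(1-m^2))}$, which vanishes because $m\ne1$.

\vspace{4pt}The dimension of $E'$ is at most $N^{2d}$. Hence, for every $l$,
$$
\DD_1(w)\ee=O(N^{-l}),\qquad\DD_1(w)\mathsf J\zeta=\eta\zeta+O(N^{-l}\|\zeta\|).
$$
By \eqref{E:small}, we get
$$
\UU(w)\ee=\ee+O(N^\kappa\eta^2),\qquad\UU(w)\mathsf J\zeta=\mathsf J\zeta+\eta\zeta+O(N^\kappa\eta^2\|\zeta\|).
$$
Now $\UU(w)\ee$ is a product state. If $\kappa_1$ is large, Lemmas \ref{L:conf} and \ref{L:prod} give a train $w'$ of order $CH$ and amplitude $N^\kappa\eta^2$ that returns it to $\ee$ up to $O(N^{-\ell})$. The exponents $\kappa$ here do not depend on $\kappa_1$. Therefore $G=\UU(w')\UU(w)$ satisfies \eqref{E:G} for sufficiently large $\kappa_1$.

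\vspace{6pt}\textbf{Step 4: the induction.} Suppose that $E(I,I')$ is accessible, with exponent $K'(\cdot)$. Keep the notation of Step 3, and set
$$
\rho'=2\rho+\kappa_1,\qquad K=K'(\rho')+\rho+\kappa_1.
$$
Let $\zeta\in E'$ and $\|\zeta\|\le N^{-K}$. The vector $\zeta'=\eta^{-1}\mathsf J\zeta$ satisfies $\|\zeta'\|\le N^{-K'(\rho')}$ and $N^{-\rho'}\|\zeta'\|=N^{-\rho}\|\zeta\|$.

We apply three trains in succession: the one given by Definition \ref{D:acc} for $\zeta'$ and $\rho'$, the one from Step 3, and the one for $-\zeta'$ and $\rho'$. By \eqref{E:small}, \eqref{E:acc}, and \eqref{E:G}, the state moves as
$$
\ee\ \longmapsto\ \ee+\zeta'\ \longmapsto\ \ee+\zeta'+\zeta\ \longmapsto\ \ee+\zeta,
$$
with an error $O(N^{-\rho}\|\zeta\|+N^{-\ell})$ at each arrow. The operators are unitary, so the errors add. Thus $E'$ is accessible, and the induction is complete. \qed

\section{Non-controllability result}

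In this section, $D$ is a ball in $\R^d$ centered at the origin, $d\ge2$, and $A$ is its Dirichlet Laplacian. We consider
$$
i\dot z=-\Delta z+w_1(t)V_1(x)z+\dots+w_k(t)V_k(x)z,\qquad z|_{\partial D}=0,
$$
with arbitrary $V_1,\dots,V_k\in C^\infty(\overline D,\R)$. The following is a variant of the obstruction of \cite{BMS}, applied to angular regularity only.

\begin{theorem}
For any $z_0\in S\cap H^\infty_{(0)}$, the points of $S\cap H^\infty_{(0)}$ that are attainable from $z_0$ in finite time with $L^1$ controls form a meagre subset of the complete metric space $S\cap H^\infty_{(0)}$.
\end{theorem}

\begin{proof}
Let $\theta$ be the polar angle in the plane $(x_1,x_2)$. Rotations of this plane commute with $A$. So a rotated solution solves the equation with rotated potentials and rotated initial state. These depend smoothly on the angle, in $L^\infty$ and $L^2$ respectively. Differentiating the Dyson series as in Lemma \ref{L:Hs}, we obtain $\|\partial_\theta^nz(t)\|\le C_{n,m}$ whenever $\|w\|_{L^1}\le m$. The attainable points therefore lie in the union of the closed sets
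$$
F_m=\{z\in S\cap H^\infty_{(0)}:\|\partial_\theta^nz\|\le C_{n,m}\text{ for all }n\},\qquad m\in\N.
$$
Let $\chi\in C_0^\infty(D)$ be non-zero, independent of $\theta$, and supported away from $\{x_1=x_2=0\}$. For $z\in F_m$ and even $s$, normalize the functions $z+j^{-s-1}\chi e^{ij\theta}$ in $L^2$. As $j\to\infty$, they converge to $z$ in $H^s_{(0)}$, while the norms of their derivatives $\partial_\theta^{s+2}$ tend to infinity. Since $s$ is arbitrary, $F_m$ has empty interior.
\end{proof}

\section{Appendix}

\subsection{Proof of Lemma \ref{L:res}}

\textbf{Step 1.} Let $X=N^{40d+4p}$. Consider the polynomials $P(x)=\alpha x^2+\beta x+\gamma$ with integer coefficients bounded by $N^5$ and $\beta^2\ne4\alpha\gamma$. We find an integer $R_p\in[X,2X]$ at which none of them is a square. The count is Jarn\'\i k's argument for lattice points on a convex arc \cite{J}.

On $[X,2X]$, such a polynomial has constant sign and $|P|\ge X/2$. If $P>0$, the function $f=\sqrt P$ satisfies
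$$
0<|f''|=\frac{|\beta^2-4\alpha\gamma|}{4P^{3/2}}\le CN^{10}X^{-3/2}.
$$
Suppose that $f$ takes integer values at integers $x_1<x_2<x_3$. Its second divided difference at these points is a non-zero rational number with denominator at most $(x_3-x_1)^3$. Hence $x_3-x_1\ge cN^{-10/3}X^{1/2}$. So each polynomial excludes at most $CN^{10/3}X^{1/2}$ integers. There are $O(N^{15})$ polynomials, and $X\ge N^{44}$, so a suitable $R_p$ exists.

\vspace{6pt}\textbf{Step 2.} Let $j\in\N$ and $j^2=\alpha R_p^2+\beta R_p+\gamma$, with integer coefficients bounded by $N^5$. By Step 1, $\beta^2=4\alpha\gamma$. If $\alpha=0$, then $\beta=0$, and we put $k=0$, $r=j$. Otherwise $4\alpha j^2=(2\alpha R_p+\beta)^2$, so $\alpha=k^2$ for an integer $k\ge1$. Then $r=j-kR_p$ equals $\beta/(2k)$. In both cases, $\alpha=k^2$, $\beta=2kr$, and $\gamma=r^2$.

If $\alpha_q=\beta_q=0$ for $q\neq p$ in \eqref{E:res}, then the constant term divided by $a_p$ is an integer, bounded by $N^5$ for large $N$. So the conclusion of (ii) follows. This proves the lemma in case (B).

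\vspace{6pt}\textbf{Step 3.} In case (A), it remains to show that $\alpha_q=\beta_q=0$ for $q\ne p$. The integers $R_q$ do not depend on $a=(a_1,\dots,a_d)$. Let $a$ vary in a compact cube in $(0,\infty)^d$. Fix $p$ and the coefficients $\alpha,\beta$, and suppose that $(\alpha_q,\beta_q)\ne0$ for some $q\neq p$. Then $B=|\alpha_qR_q^2+\beta_qR_q|\ge R_1$.

As $a_q$ varies with the other coordinates fixed, the sum in \eqref{E:res} moves at speed $B$ over an interval of length $O(B)$. The $N^4$-neighborhood of this interval contains $O(\sqrt B)$ numbers $a_pj^2$. Hence \eqref{E:res} holds for some $j$ and $|\gamma|\le N^4$ only on a set of $a$ of measure $O(N^4/\sqrt{R_1})$.

There are $O(N^{6d})$ choices of $p,\alpha,\beta$, and $\sqrt{R_1}\ge N^{20d}$. The resulting measures are summable in $N$. By the Borel--Cantelli lemma, almost every $a$ admits no such relation for large $N$. Property (i) is the usual Diophantine condition on the ratios $a_p/a_q$, which also holds almost everywhere. We define $\LL$ to be the set of side lengths for which both properties hold. \qed

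\subsection{Proof of Lemma \ref{L:mom}}

We use the classical construction of biorthogonal functions by a product and a multiplier (cf.\ \cite{FR}). We may assume that $\om=0$. Let
$$
F(y)=\prod_{\mu\in\Lambda\setminus\{0\}}\Big(1-\frac y\mu\Big),\qquad y\in\C.
$$
The factors with $|\mu|<1$ contribute at most $\varpi(1+|y|)^C$. By the counting hypothesis,
$$
\sum_{|\mu|\ge1}\ln\Big(1+\frac{|y|}{|\mu|}\Big)\le C\int_1^\infty\frac{\sqrt x\,|y|}{x(x+|y|)}\,\dd x\le C\sqrt{|y|}.
$$
Thus $F$ is entire and $|F(y)|\le C\varpi e^{C\sqrt{|y|}}$.

Fix $\chi\in C_0^\infty((-1/4,1/4))$ with integral $1$, in a Gevrey class of order less than $3/2$. Then $|\hat\chi(y)|\le Ce^{-|y|^{2/3}}$ on $\R$. Let $t_*$ be the midpoint of the given interval, and define $g$ by
$$
\hat g(y)=e^{it_*y}F(y)\hat\chi(\tau y).
$$
The interpolation conditions hold by construction. Since $C\sqrt{|y|}\le\frac12|\tau y|^{2/3}+C'\tau^{-2}$, we have
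$$
|\hat g(y)|\le C\varpi\,e^{C'/\tau^2}e^{-|\tau y|^{2/3}/2},\qquad y\in\R.
$$
By the Paley--Wiener theorem, $g$ is smooth and supported in $[t_*-\tau/4,t_*+\tau/4]$. Finally, $\|g^{(n)}\|_{L^1}\le\tau\int|y|^n|\hat g(y)|\,\dd y$, which gives the stated estimate. \qed

\begin{thebibliography}{99}

\bibitem{ACU} F. Alabau-Boussouira, P. Cannarsa, C. Urbani. Exact controllability to eigensolutions for evolution equations of parabolic type via bilinear control. arXiv:2105.05732.

\bibitem{BMS} J. M. Ball, J. E. Marsden, M. Slemrod. Controllability for distributed bilinear systems. \emph{SIAM J. Control Optim.} 20 (1982), 575--597.

\bibitem{B} K. Beauchard. Local controllability of a 1-D Schr\"odinger equation. \emph{J. Math. Pures Appl.} 84 (2005), 851--956.

\bibitem{BCKL} K. Beauchard, Y. Chitour, D. Kateb, R. Long. Spectral controllability for 2D and 3D linear Schr\"odinger equations. \emph{J. Funct. Anal.} 256 (2009).

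\bibitem{BC} K. Beauchard, J.-M. Coron. Controllability of a quantum particle in a moving potential well. \emph{J. Funct. Anal.} 232 (2006).

\bibitem{BL} K. Beauchard, C. Laurent. Local controllability of 1D linear and nonlinear Schr\"odinger equations with bilinear control. \emph{J. Math. Pures Appl.} 94 (2010), 520--554.

\bibitem{BL2} K. Beauchard, C. Laurent. Local exact controllability of the 2D Schr\"odinger--Poisson system. \emph{J. \'Ec. polytech. Math.} 4 (2017).

\bibitem{BP} K. Beauchard, E. Pozzoli. Small-time approximate controllability of bilinear Schr\"odinger equations and diffeomorphisms. arXiv preprint, 2024.

\bibitem{BCCS} U. Boscain, M. Caponigro, T. Chambrion, M. Sigalotti. A weak spectral condition for the controllability of the bilinear Schr\"odinger equation with application to the control of a rotating planar molecule. \emph{Comm. Math. Phys.} 311 (2012).

\bibitem{BD} N. Boussa\"id, A. Duca. $H^1$ local exact controllability of some one-dimensional bilinear Schr\"odinger equations. arXiv:2504.16641.

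\bibitem{BBN} M. J. Bremner, D. Bacon, M. A. Nielsen. Simulating Hamiltonian dynamics using many-qudit Hamiltonians and local unitary control. arXiv:quant-ph/0405115.

\bibitem{BDR} R. Buffe, A. Duca, T. Robert. Low-regularity evolution and control for the nonlinear Schr\"odinger equation with singular bilinear interactions. arXiv:2611.33122.

\bibitem{Ch} T. Chambrion. Periodic excitations of bilinear quantum systems. \emph{Automatica} 48 (2012).

\bibitem{CMSB} T. Chambrion, P. Mason, M. Sigalotti, U. Boscain. Controllability of the discrete-spectrum Schr\"odinger equation driven by an external field. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 26 (2009).

\bibitem{C} J.-M. Coron. \emph{Control and Nonlinearity}. American Mathematical Society, 2007.

\bibitem{DN} A. Duca, V. Nersesyan. Local exact controllability of the 1D nonlinear Schr\"odinger equation in the case of Dirichlet boundary conditions. arXiv:2202.08723.

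\bibitem{FR} H. O. Fattorini, D. L. Russell. Exact controllability theorems for linear parabolic equations in one space dimension. \emph{Arch. Rational Mech. Anal.} 43 (1971).

\bibitem{J} V. Jarn\'\i k. \"Uber die Gitterpunkte auf konvexen Kurven. \emph{Math. Z.} 24 (1926).

\bibitem{Ma} F. Marbach. Time-iteration methods for controllability. arXiv:2602.19272.

\bibitem{MN} M. Morancey, V. Nersesyan. Simultaneous global exact controllability of an arbitrary number of 1D bilinear Schr\"odinger equations. \emph{J. Math. Pures Appl.} 103 (2015).

\bibitem{Mo} I. Moyano. Controllability of a 2D quantum particle in a time-varying disc with radial data. arXiv:1611.10192.

\bibitem{N10} V. Nersesyan. Global approximate controllability for Schr\"odinger equation in higher Sobolev norms and applications. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 27 (2010).

\bibitem{N26} V. Nersesyan. Small-time global exact controllability of nonlinear Schr\"odinger equations on the circle with bilinear controls. arXiv:2611.29575.

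\bibitem{NN1} V. Nersesyan, H. Nersisyan. Global exact controllability in infinite time of Schr\"odinger equation. arXiv:1006.2602.

\bibitem{NN2} V. Nersesyan, H. Nersisyan. Global exact controllability in infinite time of Schr\"odinger equation: multidimensional case. arXiv:1201.3445.

\bibitem{P} J.-P. Puel. Local exact bilinear control of the Schr\"odinger equation. \emph{ESAIM Control Optim. Calc. Var.} 22 (2016), 1264--1281.

\end{thebibliography}

\end{document}
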